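# Motivic decomposition and conservativity of nearby cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, in characteristic zero, the standard conjecture of Lefschetz type implies Ayoub's conjecture that the motivic nearby cycle functor is conservative. In fact this functor then detects smash-nilpotence. Consequently, smash-nilpotence of cycles and finite-dimensionality of Chow motives are invariant under deformation. In the motivic decomposition theorem of Corti and Hanamura, Murre's conjecture can then be replaced by a condition on finitely many fibres. Unconditionally, we prove that Ayoub's conjecture is equivalent to the finite-dimensionality of smooth hypersurfaces.

**Contents**

1. Introduction
2. Motives and nearby cycles
3. The standard conjecture and parity of affine varieties
4. Limit motives and points
5. Unique continuation
6. Deformation invariance and decomposition in $CH\mathcal M(S)$

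## 1. Introduction

We first describe the problem, then state the results and give the plan of the paper. All fields have characteristic zero, and Chow groups have rational coefficients.

### Motivation

Corti and Hanamura [CH] constructed the category $CH\mathcal M(S)$ of Chow motives over a base. They lifted the decomposition theorem to it under two hypotheses. The standard conjectures supply the projectors modulo homological equivalence. Murre's conjecture makes homologically trivial correspondences nilpotent, so that the projectors lift to rational equivalence. How much of the second step is already contained in the first?

Kimura [Ki] showed that the required nilpotence follows from finite-dimensionality of motives. Unconditional forms of the decomposition theorem are known for semismall maps [dCM], and for fibres of abelian or Tate type [Wi], [CDN]. One would like to reach other varieties by deforming these. The difficulty is that rational equivalences pass from a generic fibre to a special one, with no evident way back.

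Ayoub isolated this difficulty in his *conservation conjecture* [Ay2, §5]: a motive whose nearby cycles vanish is zero. He showed that it implies the finite-dimensionality of hypersurfaces and the Schur-finiteness of all motives. For cycles, the model result is the theorem of Voevodsky [Ve] and Voisin [Vo1] that algebraically trivial cycles are smash-nilpotent. In that theorem the cycle moves, but the variety does not.

### Main results

Write (B) for the standard conjecture of Lefschetz type for all smooth complex projective varieties. It is a consequence of the Hodge conjecture. A morphism $u$ is *$\otimes$-nilpotent* if $u^{\otimes m}=0$ for some $m$. For cycles this is smash-nilpotence.

**Theorem 1.** *Assume* (B). *Then the following hold.*

(N) *Let $s$ be a closed point of a smooth connected curve $C$ over an algebraically closed field $k$. If $u$ is a morphism of constructible motives over $k(C)$ and $\Psi_s(u)$ is $\otimes$-nilpotent, then $u$ is $\otimes$-nilpotent.*

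(C) *For all such $C$ and $s$, the functor $\Psi_s$ is conservative on constructible motives.*

(V) *Let $X\to S$ be a smooth projective family over a smooth connected complex variety. A cycle on $X$ which is smash-nilpotent on one fibre is smash-nilpotent on every fibre.*

*Moreover, if one fibre of such a family has finite-dimensional motive, then every fibre does.*

For example, (B) implies that every projective K3 surface has finite-dimensional motive. It also implies Voevodsky's conjecture, that numerically trivial cycles are smash-nilpotent, for all powers of the generic curve of any genus (6.3, 6.4).

The main part of the proof is unconditional.

**Theorem 2.** *Each of* (N), (C), (V) *is equivalent to*

(H) *every smooth projective hypersurface of even dimension has finite-dimensional motive.*

The implication (C) $\Rightarrow$ (H) is Ayoub's. The point of the theorem is the converse, and its extension from objects to morphisms.

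Say that a motive over $\mathbb C$ is *of finite-dimensional type* if it lies in the thick subcategory generated by the finite-dimensional Chow motives.

**Theorem 3.** (See 6.5.) *Assume* (B). *Let $f:X\to S$ be a projective morphism of complex quasiprojective varieties, with $X$ smooth and connected. There is a finite stratification of $S$ with the following property. If, over each stratum, one fibre has motive of finite-dimensional type, then the decomposition theorem holds for $f$ in $CH\mathcal M(S)$.*

Theorems 1 and 3 are conditional on (B). We do not know how to remove the hypothesis on the chosen fibres, and we do not prove that (B) implies Kimura's or Murre's conjecture.

### Summary of contents

§2 collects the formalism. In §3 we deduce (H) from (B), and then deduce from (H) a parity form of Artin's vanishing theorem. In §4 we use this to construct enough tensor functors from motives to super vector spaces.

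§5 contains the main argument. For any of the resulting cohomology theories, a flat section on a curve which vanishes at one place vanishes everywhere. To prove this we multiply the section by its conjugates on a Galois cover. The product vanishes at every puncture, and the parity theorem forces it to be zero. The three theorems are deduced in §6.

Several ingredients are borrowed. Computing cycles on fibre powers of a universal family is Voisin's method [Vo2]; see also [FLV]. Generating all motives by degenerations of hypersurfaces is an idea of Ayoub [Ay2]. Lemma 4.4 combines a construction of Deligne [De, §7] with residue fields of ring spectra, as in [Ma] and [BSY]. Lemma 6.6 follows Wildeshaus [Wi].

## 2. Motives and nearby cycles

This section fixes notation and states the known results that we use.

### Motives

**2.1 Conventions.** From now on all ground fields contain $\overline{\mathbb Q}$. Let $DM(S)$ be the stable $\infty$-category of étale motives over $S$ with coefficients in $\overline{\mathbb Q}$, with its six operations and its continuity property [Ay3], [CD], [Pr]. Its unit is $\mathbf 1$, and $DM_c(S)$ is the subcategory of constructible, that is compact, objects.

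For $p:Z\to\operatorname{Spec}k$ and $A\in DM(Z)$, put $R\Gamma_c(Z,A)=p_!A$ and $R\Gamma(Z,A)=p_*A$. Let
$$\varphi(Z,A):R\Gamma_c(Z,A)\to R\Gamma(Z,A)$$
be the natural map. For $A=\mathbf 1$ we write $\varphi(Z):h_c(Z)\to h(Z)$. We have $CH_j(Z)_{\overline{\mathbb Q}}=\operatorname{Hom}(h_c(Z)(j)[2j],\mathbf 1)$.

The category $DM_c(k)$ is rigid. It contains Chow motives as a full subcategory, and they generate it as a thick subcategory. Extension of the coefficients or of the ground field is faithful, so it does not affect vanishing or nilpotence.

A morphism *factors through* a morphism $v$ if it has the form $v'vv''$. For instance, $\varphi(Z',A)$ factors through $\varphi(Z,A)$ if $Z'\subset Z$ is open.

**2.2 Finite-dimensionality.** A dualisable object $M$ is *even* if $\bigwedge^mM=0$ for some $m$, and *odd* if $M[1]$ is even. Even objects are stable under retracts, duals, tensor products and extensions [Ki], [Gu].

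A Chow motive is *finite-dimensional* if it is the sum of an even and an odd one. In that case its summands are finite-dimensional, and its homologically trivial endomorphisms are nilpotent. It is even, or odd, as soon as its cohomology is [Ki].

**2.3 Kummer motives.** Fix a compatible system of roots of unity. For a unit $g$ and $a\in\mathbb Q/\mathbb Z$, let $\mathcal L_a(g)$ be the invertible motive given by the $a$-eigenspace of a cover extracting a root of $g$. It is multiplicative in $g$ and in $a$.

Let $j$ be the inclusion of the complement of a simple normal crossing divisor in a smooth variety. Let $\mathcal L=\bigotimes\mathcal L_{a_i}(g_i)$ be defined on this complement. *Then $j_*\mathcal L$ vanishes on each component $D$ of the divisor whose exponent $\sum a_i\operatorname{ord}_D(g_i)$ is nonzero.*

Indeed, pass locally to a Kummer cover. There the restriction of $j_*\mathbf 1$ to a stratum is a sum of shifted Tate twists, on which the inertia group acts trivially.

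### Nearby cycles

**2.4 Reminder.** Let $\mathcal O=k[\varepsilon]_{(\varepsilon)}$, and let $\mathcal X$ be quasiprojective over $\mathcal O$, with fibres $i:\mathcal X_0\to\mathcal X$ and $j:\mathcal X_\eta\to\mathcal X$. Ayoub's functor $\Psi:DM(\mathcal X_\eta)\to DM(\mathcal X_0)$ is
$$\Psi=\bigoplus_{b\in\mathbb Q/\mathbb Z}\Psi^b,\qquad \Psi^bA=i^*j_*\bigl(A\otimes\mathcal L_{-b}(\varepsilon)\otimes\mathcal Log(\varepsilon)\bigr).$$
The logarithm motive $\mathcal Log$ is a commutative algebra, and a filtered colimit of iterated extensions of Tate twists. We use the following properties [Ay1, Ch. 3], [Ay3, §§10–11]; see also [Pr, Ch. 1].

(1) $\Psi$ preserves colimits and constructibility, and is lax symmetric monoidal, compatibly with the grading. It commutes with proper direct image and with extension of $k$. There are natural monoidal maps $g^*\Psi\to\Psi g^*$, which are invertible for smooth $g$.

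(2) If $\mathcal X$ is smooth over $\mathcal O$ and $A$ is dualisable on $\mathcal X$, then $\Psi(A_\eta)=\Psi^0(A_\eta)=i^*A$.

(3) Let $s$ be a rational point of a smooth curve $C$, with uniformiser $\varepsilon$. The resulting functor $\Psi_s:DM(k(C))\to DM(k)$ is symmetric monoidal, and is left inverse to pull back. This applies in particular to $\Psi:DM(k(\varepsilon))\to DM(k)$.

(4) There is an exact triangle $i^*j_*A\to\Psi^0A\to\Psi^0A(-1)$.

**2.5 Lemma.** *The map $\varphi(\mathcal X_0,\Psi A)$ factors through $\Psi\varphi(\mathcal X_\eta,A)$.*

*Proof.* Choose a compactification $c:\mathcal X\to\overline{\mathcal X}$ over $\mathcal O$. The composite
$$c_!\Psi A\to\Psi c_!A\to\Psi c_*A\to c_*\Psi A$$
is the identity on $\mathcal X_0$, so it is the canonical map. Now push forward along the proper map $\overline{\mathcal X}\to\operatorname{Spec}\mathcal O$. ∎

## 3. The standard conjecture and parity of affine varieties

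The aim of this section is to derive the following statement (P) from (B). It is the only hypothesis used in §§4–5.

**3.1 Definition.** A smooth affine equidimensional variety is *framed* if its cotangent bundle is stably free. We denote by (P) the statement:

(P) *For every framed variety $Z$ of dimension $n$ over any field, $\varphi(Z)[n]$ factors through an even motive.*

**3.2 Proposition.** (B) *implies* (H).

**3.3 Proposition.** (H) *implies* (P).

We need the following consequences of (B) [Kl], [An, Th. 0.5 and its proof].

**3.4 Reminder.** Assume (B). Then the Künneth projectors are algebraic, and homological and numerical equivalence agree. Let $X\to S$ be smooth and projective over a smooth connected complex variety. Then every monodromy invariant algebraic class on a fibre is the restriction of an algebraic class on $X$.

### Proof of 3.2

The determinant of a generic motive is algebraic by 3.4. We degenerate this cycle, using a character of large order to keep track of its limit.

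Let $Y=\{G=0\}\subset\mathbb P^{n-1}$ be smooth of degree $d$, with $n$ even. We may assume that the ground field is $\mathbb C$. Put $\ell=(d-1)^n+1$, choose $D>\max(d,2\ell)$, and put $r=(D-1)^n$. Choose a prime $m>\max(r,D)$, and put $a=1/m$. For a polynomial $f$ in $n$ variables let
$$M(f)=R\Gamma_c(\{f\ne0\},\mathcal L_a(f)).$$

Suppose that $f$ has degree $\delta<m$, and defines a smooth hypersurface in $\mathbb P^n$ transversal to the hyperplane at infinity. By 2.3, the map forgetting supports is an isomorphism. Thus $M(f)$ is a retract of the motive of a smooth compactification of the cyclic cover, so it is a Chow motive. Its dual is obtained by replacing $a$ with $-a$ and twisting by $(n)[2n]$.

By Artin vanishing, the Betti realisation of $M(f)$ is concentrated in the even degree $n$. By the Euler characteristic, it has dimension $(\delta-1)^n$.

Let $V$ be the affine space of polynomials of degree $\le D$. Let $M$ be the motive of the generic polynomial, over $K=\mathbb C(V)$. It has rank $r$.

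**Step 1.** *Betti realisation is injective on $\operatorname{End}(M^{\otimes\ell})$.*

Consider
$$T=\{(f,x_1,y_1,\dots,x_{2\ell},y_{2\ell})\in V\times(\mathbb A^n\times\mathbb G_m)^{2\ell}: y_i^m=f(x_i)\}.$$
Then $\operatorname{End}(M^{\otimes\ell})$ is an eigenspace of $\mu_m^{2\ell}$ in $CH_{n\ell}(T_K)_{\overline{\mathbb Q}}$. The character is a faithful character on $\ell$ "positive" factors and its inverse on $\ell$ "negative" factors. The group $CH_{n\ell}(T_K)$ is a quotient of $CH_{n\ell+\dim V}(T)$.

Stratify $T$ by the partition of $\{1,\dots,2\ell\}$ recording which $x_i$ coincide. Suppose that the partition has $c$ blocks. Since $D>2\ell$, the $c$ points impose independent conditions on $f$. The components of the stratum are indexed by the ratios $y_i/y_j\in\mu_m$ within the blocks. Each is an affine bundle over an open subset of $(\mathbb A^n\times\mathbb G_m)^c$.

The Chow group of such a component is therefore spanned by its fundamental class, which has dimension $nc+\dim V$. So only $c=\ell$ contributes.

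The group $\mu_m^{2\ell}$ permutes the components transitively, with stabiliser one diagonal $\mu_m$ for each block. Hence our character occurs at most once, and only if each block has as many positive as negative indices. There are $\ell!$ such partitions with $\ell$ blocks.

It follows that $\dim\operatorname{End}(M^{\otimes\ell})\le\ell!$. As $r\ge\ell$, the $\ell!$ permutations have linearly independent realisations. This proves Step 1.

**Step 2.** Over a dense open subset $V^\circ\subset V$, the motive $M$ is a summand of the motive of a smooth projective family. The group $H_1(V^\circ,\mathbb Z)$ is generated by loops around divisors, and these have quasi-unipotent monodromy. So the determinant of the local system of $M$ has finite order.

Let $\mathcal A$ be the Artin motive of rank one with this monodromy. Choose $v_0\in V^\circ(\mathbb C)$ and put $L=\mathcal A\otimes\bigwedge^rM_{v_0}$. Apply 3.4 to the identification of the fibres at $v_0$, and to its inverse. This gives morphisms $\bigwedge^rM\to L\to\bigwedge^rM$ over $K$ whose composite $e$ realises to the identity.

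Regard $e$ as an endomorphism of $M^{\otimes r}$, and take its partial trace over the last $r-\ell$ factors. Step 1 allows us to compute the result in cohomology. If $\operatorname{Alt}_\ell$ is the antisymmetriser, we get
$$\operatorname{tr}_{r-\ell}(e)=\binom r\ell^{-1}\operatorname{Alt}_\ell\quad\text{in }\operatorname{End}(M^{\otimes\ell}).\tag{$*$}$$

**Step 3.** Let $u$ be a generic polynomial of degree $<d$ with $u(0)=1$. Let $v$ be a generic form of degree $d$, and $w$ a generic sum of forms of degrees $d+1,\dots,D$. Let $k$ be the field generated over $\mathbb C$ by their coefficients. The coefficients of
$$f=\varepsilon^du+G+\varepsilon v+w$$
are algebraically independent over $\mathbb C$, so they define an embedding $K\subset k(\varepsilon)$. We claim that
$$\Psi M=M'\oplus M'',\qquad M'=\Psi^0M,\qquad M''=\Psi^{da}M=M(1+G).$$

Blow up $\mathbb P^n_{\mathcal O}$ at the origin of the special fibre. The new special fibre is $E\cup P$, where $E\cong\mathbb P^n$ is exceptional. We have $\operatorname{div}f=H+dE-DH_\infty$, with $H$ the strict transform of $\{f=0\}$.

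Here $H\cap E=\{\varepsilon^d+G=0\}$, and $H\cap P$ is the strict transform of $\{G+w=0\}$. By smoothness of $Y$ and Bertini's theorem, $H+H_\infty+E+P$ has simple normal crossings.

The exponents of $\mathcal L_a(f)\otimes\mathcal L_{-b}(\varepsilon)$ along $H,H_\infty,E,P$ are $a,-Da,da-b,-b$. By 2.3, $\Psi^bM=0$ unless $b\in\{0,da\}$. For $b=da$ the nearby cycles vanish on $P\cup H$. On $E\setminus(P\cup H)$ they equal $\mathcal L_a(1+G)$, by 2.4(2). This proves the claim.

**Step 4.** *$M''$ is even.*

The motive $\Psi\mathcal A$ is invertible, hence indecomposable. So $\Psi L$ lies in a single degree of the $\mathbb Q/\mathbb Z$-grading. On the other hand, $\bigwedge^jM''\otimes\bigwedge^{r-j}M'$ has degree $jda$. These degrees are distinct for $0\le j\le r$, since $m>r$ and $m\nmid d$.

Hence $\Psi e$ is supported on just one of these summands. Since $\operatorname{tr}\Psi e=1$, that summand has nonzero realisation. Therefore $j\le(d-1)^n<\ell$.

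Thus $\Psi e$ kills $M''^{\otimes\ell}\otimes(\Psi M)^{\otimes(r-\ell)}$. Apply $\Psi$ to $(*)$ and restrict to $M''^{\otimes\ell}$. The left side vanishes, so $\bigwedge^\ell M''=0$.

**Step 5.** Let $\mathcal L$ denote $\mathcal L_a(1+G)$, extended by zero. The motive $R\Gamma_c(\mathbb A^n/\mu_d,\mathcal L)$ is a summand of $M''$, so it is even. Blowing up the vertex gives the total space $\widetilde Z$ of $\mathcal O_{\mathbb P^{n-1}}(-d)$, and a triangle
$$R\Gamma_c(\mathbb A^n/\mu_d,\mathcal L)\to R\Gamma_c(\widetilde Z,\mathcal L)\oplus\mathbf 1\to h(\mathbb P^{n-1}).$$

The function $G$ is linear on the fibres of $\widetilde Z\to\mathbb P^{n-1}$, and trivialises this bundle away from $Y$. Since $R\Gamma_c(\mathbb G_m,\mathcal L_a(z))=0$, we get $R\Gamma_c(\widetilde Z,\mathcal L)=h(Y)(-1)[-2]$. The triangle now shows that $h(Y)$ is even. ∎

### Proof of 3.3

Suppose first that $n$ is even. Embed $Z\subset\mathbb A^{n+c}$ with $c$ odd and with free conormal bundle. Lift a basis of that bundle to equations $f_1,\dots,f_c$, so that $Z$ is open in their zero scheme. Let $g$ be a general polynomial of large degree, and consider the $\mathcal O$-scheme
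$$\mathcal X=\Bigl\{f_i(x)=\varepsilon y_i,\ \ \sum y_i^2=1+\varepsilon g(x)\Bigr\}.$$

Its generic fibre is $\{\sum f_i^2=\varepsilon^2+\varepsilon^3g\}$. The projective closure $Y$ of this hypersurface has even dimension. It is smooth, as one sees by letting $\varepsilon\to\infty$. So $h(Y)$ is even by (H).

The scheme $\mathcal X$ is smooth over $\mathcal O$ along the open subset $Z\times Q$ of $\mathcal X_0$, where $Q=\{\sum y_i^2=1\}$. By 2.5, $\varphi(Z)\otimes\varphi(Q)$ factors through the even motive $\Psi h(Y)$.

The primitive summand of the even-dimensional quadric $\overline Q$ is an even Tate motive. It restricts to zero at infinity, so its identity factors through $\varphi(Q)$. Hence $\varphi(Z)$ factors through an even motive.

If $n$ is odd, apply this to $Z\times(E\setminus0)$, with $E$ an elliptic curve. The identity of the odd motive $h^1(E)$ factors through $\varphi(E\setminus0)$, and $\mathbf 1$ is a retract of $h^1(E)\otimes h^1(E)^\vee$. So $\varphi(Z)$ factors through the tensor product of an even and an odd motive. ∎

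## 4. Limit motives and points

In this section we choose convenient even generators for $DM_c(K)$. We then show that tensor functors to super vector spaces detect $\otimes$-nilpotence.

### Limit motives

**4.1 Definition.** Let $W$ be framed over a field. A motive $M\in DM(W)$ is *clean* if $\mathrm{id}_M$ factors through $(q_!\mathbf 1\to q_*\mathbf 1)(j)[n]$ for some $j$ and $q$. Here $q:Z\to W$ must be smooth and affine of relative dimension $n$, with $\Omega_{Z/W}$ stably free and $q_!\mathbf 1$ dualisable.

A *limit motive* over a field $K$ is a motive $\Psi M$, with $M$ clean over $K(\varepsilon)$.

By Poincaré duality, $q_*\mathbf 1$ is the dual of $q_!\mathbf 1(n)[2n]$. So clean motives are stable under pull back, tensor product and duality. Limit motives are therefore stable under tensor product and duality.

In 4.1 the variety $Z$ is framed, and $\varphi(W,M)$ factors through $\varphi(Z)(j)[n]$. Hence, under (P),
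$$\varphi(W,M)[\dim W]\ \text{ factors through an even motive.}\tag{$**$}$$
In particular, under (P), clean motives over a field are even, and so are limit motives.

**4.2 Proposition.** *Limit motives generate $DM_c(K)$ as a thick subcategory.*

*Proof.* Let $\mathcal T$ be the thick subcategory they generate. It is stable under twists. Let $X$ be smooth, projective and connected of dimension $n$. By induction, assume that $\mathcal T$ contains the motives of varieties of smaller dimension.

Choose a dense open $Z\subset X$ which is also open in a hypersurface $\{f=0\}\subset\mathbb A^{n+1}$. Let $g$ be a general polynomial of the same degree as $f$, and $l$ a general linear form. Put
$$\mathcal Y=\{f+\varepsilon g=0,\ 1+\varepsilon l\ne0\},\qquad M=R\Gamma_c(\mathcal Y_\eta,\mathcal L_{1/2}(1+\varepsilon l))[n].$$

The projective closure of $\mathcal Y_\eta$ is smooth. Its boundary consists of two transversal hyperplane sections, both of exponent $1/2$. By 2.3, $M$ is clean, with the étale double cover of $\mathcal Y_\eta$ as the framed variety.

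By 2.5, $\varphi(Z)[n]$ factors through $\Psi M$. So $\varphi(Z)$ is zero in $DM_c(K)/\mathcal T$. But both maps $h_c(Z)\to h(X)\to h(Z)$ are invertible in this quotient. Hence $h(X)\in\mathcal T$. ∎

### Points

**4.3 Definition.** A *periodic field* is a commutative ring spectrum $R$ with $\pi_*R=\kappa[\beta^{\pm1}]$, where $\kappa$ is a field of characteristic zero and $\deg\beta=2$.

A *point* of $K$ is a colimit preserving symmetric monoidal functor $\Phi:DM(K)\to\operatorname{Mod}(R)$, with $R$ a periodic field. We write $\Phi^+=\pi_0\Phi$ and $\Phi^-=\pi_1\Phi$. If $k\subset K$, we say that $\Phi$ lies *over* its restriction to $DM(k)$.

The homotopy category of $\operatorname{Mod}(R)$ is the category of super vector spaces over $\kappa$. So $\Phi^-$ vanishes on even motives, and $\Phi^+$ vanishes on odd ones.

**4.4 Lemma.** *Assume* (P).

(1) *If a morphism $u$ of $DM_c(K)$ is not $\otimes$-nilpotent, then $\Phi(u)\ne0$ for some point $\Phi$.*

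(2) *Every point of $K$ extends to a point of $\overline K$, after an extension $R\to R'$ of periodic fields.*

*Proof.* (1) By duality, assume that $u:\mathbf 1\to X$. Call a commutative algebra $A$ in $DM(K)$ *admissible* if all the classes $u^m:\mathbf 1\to X^{\otimes m}\otimes A$ are nonzero. Write $\pi_*A=\pi_*\operatorname{Map}(\mathbf 1,A)$.

The algebra $\mathbf 1[\beta^{\pm1}]$ is admissible. Filtered colimits of admissible algebras are admissible, since $\mathbf 1$ is compact. We describe three ways of enlarging an admissible $A$.

(a) *A limit motive $N$ can be made free.* As $N$ is even, its dimension is an integer $r\ge0$. Suppose that $N\otimes A=A^i\oplus N'$ with $i<r$. Put $A'=\operatorname{Sym}_A(N'\oplus N'^\vee)[\delta^{-1}]$, where $\delta$ is the coevaluation.

The class $\delta^j$ is the coevaluation of $\operatorname{Sym}^jN'$. It is a split monomorphism, because $\dim\operatorname{Sym}^jN'\ne0$. So $A'$ is admissible. The tautological maps $A'\to N'\otimes_AA'\to A'$ compose to $\delta$, so one more free summand splits off.

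When $i=r$, the module $N'$ is even of dimension $0$. The partial trace of a vanishing antisymmetriser down to one factor is then a nonzero multiple of $\mathrm{id}_{N'}$. Thus $N'=0$.

(b) *An even class $x\in\pi_*A$ can be killed or inverted.* Put $A/x=A\otimes_{\mathbb Q[x]}\mathbb Q$, which is the cofibre of $x$. Suppose that neither $A/x$ nor $A[x^{-1}]$ is admissible. Then $u^m=xv$ and $x^ju^m=0$ for some $m,j,v$. This gives $u^{m(j+1)}=0$, a contradiction.

(c) *An odd class $y$ can be killed.* Put $A'=A\otimes_{\mathbb Q[y]}\mathbb Q$. As $\mathbb Q[y]$ is an exterior algebra, there is a triangle $A'[\deg y]\to A\to A'$. If $u^m$ vanishes over $A'$, then $u^{2m}$ vanishes over $A$. So $A'$ is admissible.

Iterating transfinitely, we obtain an admissible $A$ over which all limit motives are free, and such that $R=\operatorname{Map}(\mathbf 1,A)$ is a periodic field. The lax monoidal functor $\Phi=\operatorname{Map}(\mathbf 1,-\otimes A)$ preserves colimits. It is monoidal on limit motives, hence everywhere by 4.2. Finally $\Phi(u)\neq0$.

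(2) $DM(\overline K)$ is the category of modules in $DM(K)$ over $\operatorname{colim}h(\operatorname{Spec}K')$, where $K'/K$ runs over the finite subextensions. Each term has $\mathbf 1$ as a retract, so $\Phi$ sends this algebra to a nonzero $R$-algebra. By (b) and (c), with $u$ the identity, the latter maps to a periodic field $R'$. Applying $\Phi$ and extending scalars to $R'$ gives the required point. ∎

## 5. Unique continuation

Throughout this section we assume (P). Let $k$ be algebraically closed, $C$ a smooth connected projective curve over $k$, and $K=k(C)$. Fix a point $F:DM(k)\to\operatorname{Mod}(R)$. We shall prove:

**5.1 Theorem.** *Any two points of $K$ over $F$ kill the same morphisms of $DM_c(K)$.*

We first treat sections of limit motives, and then reduce the general case to this one.

### Sections of limit motives

**5.2 Definition.** A *model* consists of:

- a dense affine open $U\subset C$ with trivial cotangent bundle;
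- a function $\delta\in1+\varepsilon\,k[U][\varepsilon]$;
- a clean motive $M$ on the generic fibre of $\mathcal W=U_{\mathcal O}[1/\delta]$.

Since $\mathcal W_0=U$, a model gives a motive $N=\Psi M\in DM(U)$.

Its generic fibre $N_K$ is a limit motive. By continuity, every limit motive over $K$ has models on all sufficiently small $U$. By 2.5 and $(**)$, the map $\varphi(U,N)$ factors through an odd motive. So it is zero on $F^+$.

For $s\in C(k)$, let $B_sN=i^*j_*N_K$ be the cohomology of the punctured neighbourhood of $s$. There is a triangle
$$R\Gamma_c(U,N)\to R\Gamma(U,N)\to\bigoplus_{s\notin U}B_sN.$$
We conclude that, for every model,
$$F^+R\Gamma(U,N)\to\bigoplus_{s\notin U}F^+B_sN\quad\text{is injective.}\tag{$\dagger$}$$
The next proposition says that a single $s$ is enough.

**5.3 Proposition.** *Let $N$ come from a model on $U$, and let $\sigma\in F^+R\Gamma(U,N)$. The following are equivalent.*

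(a) *$\sigma=0$.*

(b) *The image of $\sigma$ in $F^+B_sN$ is zero for some $s\in C(k)$.*

(c) *The image $\sigma_\Phi$ of $\sigma$ in $\Phi^+N_K$ is zero for some point $\Phi$ over $F$.*

*Proof.* Clearly (a) implies (b) and (c).

**Step 1.** *If* (b) *holds, then $\sigma_\Phi=0$ for every $\Phi$ over $F$.*

By 4.4(2), extend $\Phi$ to a point $F'$ of $k'=\overline K$. Extend scalars in the model from $k$ to $k'$. The generic point of $U$ gives a rational point $t\in U(k')$. We must show that the value $\sigma(t)\in F'^+(t^*N)$ is zero.

By Riemann–Roch there is a function $g$ on $C_{k'}$ whose only zero is $t$, and which has poles at $s$ and at all points of $C\setminus U$. Indeed, take for $1/g$ a nonzero function that is regular away from $t$ and vanishes at these points.

Choose a finite cover $\rho:\widetilde C\to C_{k'}$ such that $g\rho:\widetilde C\to\mathbb P^1$ is Galois, with group $\Gamma$. Let $\widetilde U$ be the inverse image of $\mathbb A^1$.

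We can arrange that $\widetilde U$ has trivial cotangent bundle. For each branch point $b\in\mathbb A^1$, with ramification index $e_b$, adjoin $y_b=(g-b)^{1/e_b}$. The cover remains Galois. By Abhyankar's lemma, its ramification indices over $\mathbb A^1$ do not change. The form $dg/\prod y_b^{e_b-1}$ then has no zeros or poles on $\widetilde U$.

For $\gamma\in\Gamma$, the map $\rho_\gamma=\rho\gamma$ sends $\widetilde U$ into $U$. The function $\prod\rho_\gamma^*\delta$ and the clean motive $\widetilde M=\bigotimes\rho_\gamma^*M$ form a model on $\widetilde U$. Put $\widetilde N=\Psi\widetilde M$. By 2.4(1) there is a natural map $\bigotimes\rho_\gamma^*N\to\widetilde N$. Let
$$\nu\in F'^+R\Gamma(\widetilde U,\widetilde N)$$
be the image of the cup product of the classes $\rho_\gamma^*\sigma$.

The group $\Gamma$ is transitive on $\widetilde C\setminus\widetilde U$, and some point of this set lies over $s$. So for each $x\in\widetilde C\setminus\widetilde U$ there is $\gamma$ with $\rho_\gamma(x)=s$. The factor $\rho_\gamma^*\sigma$ vanishes on the punctured neighbourhood of $x$. Hence $\nu$ maps to zero in $F'^+B_x\widetilde N$. By $(\dagger)$, $\nu=0$.

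Choose $\tilde t\in\widetilde U$ over $t$. Since $t$ is the only zero of $g$, we have $\rho_\gamma(\tilde t)=t$ for *all* $\gamma$. Since $t$ lies over the generic point of $U$, the map $t^*N\to\Psi t^*M$ is invertible. Therefore the map
$$R\Gamma(\widetilde U,\widetilde N)\to\Psi\tilde t^*\widetilde M=(t^*N)^{\otimes|\Gamma|}$$
sends $\nu$ to $\sigma(t)^{\otimes|\Gamma|}$. A vector with a vanishing tensor power is zero, so $\sigma(t)=0$.

**Step 2.** (b) *implies* (a).

For each $x\in C\setminus U$, the functor $F\Psi_x$ is a point over $F$. By Step 1, $\sigma$ maps to zero in $F^+\Psi_xN_K$.

The motive $\Psi_x^0N_K$ is a summand of $\Psi_xN_K$, so it is even. By 2.4(4), the map $F^+B_xN\to F^+\Psi_xN_K$ is therefore injective. Now $(\dagger)$ gives $\sigma=0$.

**Step 3.** (c) *implies* (a).

Pass to $k'$, $F'$ and $t$ as in Step 1. The map $R\Gamma(U,N)\to B_tN$ factors through $t^*N$. So (b) holds over $k'$, at the point $t$. By Step 2, $\sigma$ vanishes in $F'R\Gamma(U_{k'},N)=FR\Gamma(U,N)\otimes_RR'$. Hence $\sigma=0$. ∎

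### Proof of 5.1

Let $\Phi_1,\Phi_2$ be points over $F$. Consider the symmetric monoidal functor
$$\iota:DM(K)\to\mathcal D=DM(K)\otimes_{DM(k)}\operatorname{Mod}(R).$$
Each $\Phi_i$ extends to a symmetric monoidal functor on $\mathcal D$.

The direct image $p_*:DM(K)\to DM(k)$ preserves colimits and satisfies the projection formula. So its adjunction with $p^*$ survives extension of scalars along $F$. For a motive $N$ coming from a model, this gives
$$\operatorname{Hom}_{\mathcal D}(\mathbf 1,\iota N_K)=F^+p_*N_K=\operatorname{colim}_UF^+R\Gamma(U,N).$$

Let $\mathcal H\subset\mathcal D$ be the closure of the images of the limit motives under extensions and retracts. It is stable under tensor products, duals and exterior powers. Both $\Phi_i^-$ vanish on it.

**Step 1.** *Each $\Phi_i$ is faithful on $\mathcal H$.*

By duality it suffices to show that $\operatorname{Hom}(\mathbf 1,H)\to\Phi_i^+H$ is injective. For limit motives this is 5.3. The property passes to retracts.

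It also passes to an extension $H'\to H\to H''$. A class in the kernel maps to zero in $H''$, so it lifts to $H'$. The lift is killed by $\Phi_i$, because $\Phi_i^+H'\to\Phi_i^+H$ is injective. So the lift is zero.

**Step 2.** *For $\alpha:H_0\to H'$ in $\mathcal H$, there is $\tau:H'\to H$ in $\mathcal H$ with $\tau\alpha=0$ and $\ker\Phi_2^+\tau=\operatorname{im}\Phi_2^+\alpha$.*

Let $r$ be the rank of $\Phi_2^+\alpha$, and put $H=(\bigwedge^rH_0)^\vee\otimes\bigwedge^{r+1}H'$. Let $\tau$ be adjoint to
$$\textstyle\bigwedge^rH_0\otimes H'\xrightarrow{\ \wedge^r\alpha\otimes1\ }\bigwedge^rH'\otimes H'\to\bigwedge^{r+1}H'.$$
The statement about the kernel is linear algebra. In particular $\Phi_2(\tau\alpha)=0$, and Step 1 gives $\tau\alpha=0$.

**Step 3.** *For $X$ in the thick subcategory generated by $\mathcal H$, there is $v:X\to H$ with $H\in\mathcal H$ and $\Phi_2^+v$ injective.*

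The property passes to retracts, and $\mathcal D$ is $2$-periodic. So we may assume that there is a triangle $X'\to X\to H_0[e]$, with $H_0\in\mathcal H$ and $e\in\{0,1\}$, and that $v':X'\to H'$ has been constructed.

If $e=0$, let $H$ be the pushout of $X\leftarrow X'\to H'$. It is an extension of $H_0$ by $H'$, so it lies in $\mathcal H$. The map $\Phi_2^+H'\to\Phi_2^+H$ is injective, and a diagram chase shows that $\Phi_2^+X\to\Phi_2^+H$ is injective.

If $e=1$, apply Step 2 to the composite $H_0\to X'\to H'$. Then $\tau v'$ extends to a map $v:X\to H$. We have $\Phi_2^+X=\operatorname{coker}(\Phi_2^+H_0\to\Phi_2^+X')$. Since $\Phi_2^+v'$ is injective, so is $\Phi_2^+v$.

**Step 4.** Let $u$ be a morphism of $DM_c(K)$ with $\Phi_2(u)\ne0$. By duality assume that $u:\mathbf 1\to X$. By 4.2, Step 3 applies to $\iota X$, and it gives $v$ with $v\circ\iota u\ne0$. By Step 1, $\Phi_1(v\circ\iota u)\ne0$. So $\Phi_1(u)\ne0$. Exchanging the two points finishes the proof. ∎

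## 6. Deformation invariance and decomposition in $CH\mathcal M(S)$

We now prove the theorems of the introduction, beginning with the unconditional one.

### Proof of Theorem 2

Assume (H). Then (P) holds by 3.3. Let $u$ be a morphism of $DM_c(K)$ which is not $\otimes$-nilpotent. By 4.4 there is a point $\Phi$ with $\Phi(u)\ne0$. Let $F$ be its restriction to $k$.

The functor $F\Psi_s$ is a second point over $F$. By 5.1, $F\Psi_s(u)\ne0$. So $\Psi_s(u)$ is not $\otimes$-nilpotent. This proves (N). Applying (N) to identity morphisms gives (C).

A cycle on a smooth projective family $f:X\to S$ is a morphism $\mathbf 1\to f_*\mathbf 1(j)[2j]$ of dualisable motives. So (N) implies (V), by Lemma 6.1 below.

For the converses we follow [Ay2]. Join a smooth hypersurface of even dimension to the Fermat hypersurface by a pencil. The Fermat motive is finite-dimensional by [SK] and [Ki], hence even. So some antisymmetriser vanishes on that fibre.

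Under (C), the antisymmetriser vanishes on the generic fibre. It then vanishes on all smooth fibres, by 2.4(2). Under (V), it is a $\otimes$-nilpotent idempotent on each smooth fibre. It is therefore zero, because a $\otimes$-nilpotent endomorphism of a dualisable object is nilpotent. Either way (H) holds. ∎

**6.1 Lemma.** *Assume* (N). *Let $S$ be a connected variety over an algebraically closed field, and $u$ a morphism of dualisable objects of $DM(S)$. If $u$ is $\otimes$-nilpotent at one point of $S$, closed or not, then it is so at every point.*

*Proof.* After extending the ground field, we may assume that the two points are rational. They are joined by a chain of smooth curves mapping to $S$, so we may assume that $S$ is a smooth curve. Then $u_s=\Psi_s(u_K)$ for every closed point $s$, by 2.4(2). Hence $u_s$ is $\otimes$-nilpotent if and only if $u_K$ is. ∎

### Proof of Theorem 1

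Statements (N), (C) and (V) follow from 3.2 and Theorem 2. It remains to prove:

**6.2 Theorem.** *Assume* (B). *Let $X\to S$ be smooth and projective over a smooth connected complex variety, and let $s,t\in S(\mathbb C)$. If $h(X_s)$ is finite-dimensional, then so is $h(X_t)$.*

*Proof.* By 3.4 there is a relative correspondence $p$ which induces the projector onto even cohomology on each fibre. By 2.2, a power of $p^2-p$ vanishes at $s$. By 6.1, a higher power vanishes at $t$ as well.

Replace $p$ by a suitable polynomial in $p$. We may then assume that $p_s$ and $p_t$ are idempotent, with unchanged realisations.

By 2.2, the image of $p_s$ is even and the image of $1-p_s$ is odd. So for large $m$ the relative correspondences $\bigwedge^mp$ and $\operatorname{Sym}^m(1-p)$ vanish at $s$. At $t$ they are $\otimes$-nilpotent idempotents, hence zero. ∎

**6.3 Example.** Every polarised K3 surface deforms to one of Picard number $20$, and these have finite-dimensional motive [Pe]. So (B) implies that all complex projective K3 surfaces have finite-dimensional motive.

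**6.4 Corollary.** *Assume* (B). *Let $X\to S$ be smooth and projective over a smooth connected $\overline{\mathbb Q}$-variety. Suppose that, along some curve in $S$, the family has a strictly semistable degeneration all of whose closed strata have Tate motives. Then numerically trivial cycles on powers of the geometric generic fibre are smash-nilpotent.*

This applies to the generic curve of genus $g$, which degenerates to a union of rational curves.

*Proof.* Such a cycle $z$ extends over a smooth alteration $S'\to S$. It is homologically trivial on all fibres by 3.4. Lift a finite cover $C$ of the given curve to $S'$, and let $s$ lie over the point of degeneration.

Nearby cycles are unchanged by finite base change. For a semistable family they lie in the thick subcategory generated by twists of the motives of the strata [Ay1, §§3.3, 3.5]. So $\Psi_sz$ is a morphism $\mathbf 1\to T$, with $T$ a mixed Tate motive over $\overline{\mathbb Q}$. Its Betti realisation is zero. This follows from 5.1, applied to the periodic Betti point of an embedding $\overline{\mathbb Q}(C)\subset\mathbb C$.

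By [Le] and Borel's theorem, $T=\bigoplus T_i[-i]$, where the $T_i$ are iterated extensions of Tate twists. On such objects Betti realisation is faithful, and $\operatorname{Ext}^j=0$ for $j\neq0,1$. Hence $\Psi_sz$ factors through the odd motive $T_{-1}[1]$.

Its $m$-th tensor power then factors through $\operatorname{Sym}^m(T_{-1}[1])$, which vanishes for large $m$. We conclude by (N) and 6.1. ∎

### The decomposition theorem

Let $f:X\to S$ be as in Theorem 3. The motive $f_*\mathbf 1$ is constructible. So $S$ has a finite stratification by connected locally closed subvarieties $S_\alpha$ on each of which $f_*\mathbf 1$ is dualisable. Fix one.

**6.5 Decomposition theorem in $CH\mathcal M(S)$.** *Assume* (B). *Suppose that each $S_\alpha$ contains a closed point $s_\alpha$ with $h(X_{s_\alpha})$ of finite-dimensional type. Then:*

(1) *Every element of $CH_{\dim X}(X\times_SX)$ acting as zero on $Rf_*\mathbb Q_X$ is nilpotent.*

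(2) *Write ${}^pR^mf_*\mathbb Q_X=\bigoplus_k\mathcal{IC}V_k^m[k]$, as in* [CH, 4.7]. *There is a decomposition*
$$h_SX\cong\bigoplus_{m,k}M_k^m\quad\text{in }CH\mathcal M(S),$$
*where $M_k^m$ realises to $\mathcal{IC}V_k^m[k-m]$. The summands are unique up to isomorphism.*

*Proof.* (1) The ring of relative correspondences is $\operatorname{End}(f_*\mathbf 1)$ [Ji]. Let $u$ be an element with zero realisation. The stalk of $f_*\mathbf 1$ at $s_\alpha$ is $h(X_{s_\alpha})$. By 6.6 below, a power of $u$ vanishes there. By 6.1, $u$ is nilpotent at every point of $S$, closed or not.

By continuity and Noetherian induction, $u$ is nilpotent on each piece of some finite stratification. If $u^a$ vanishes on an open set and $u^b$ on its complement, the localisation triangle gives $u^{a+b}=0$. So $u$ is nilpotent.

(2) The standard conjecture of Hodge type holds in characteristic zero. So by [CH, 4.12], the projectors onto the $\mathcal{IC}V_k^m[k]$ lie in the image of
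$$CH_{\dim X}(X\times_SX)\to\prod_m\operatorname{End}({}^pR^mf_*\mathbb Q_X).$$

An element of the kernel acts on $Rf_*\mathbb Q_X$ by a strictly triangular matrix [CH, proof of 5.9]. It is therefore nilpotent by (1).

Complete systems of orthogonal idempotents lift modulo a nil ideal, and any two lifts are conjugate. The images of the lifted idempotents are the required $M_k^m$. ∎

**6.6 Lemma.** *Assume* (B). *If $M$ is of finite-dimensional type, then every endomorphism $u$ of $M$ with zero Betti realisation is nilpotent.*

*Proof.* The weight complex of $M$ [Bo] is a bounded complex $M^\bullet$ of finite-dimensional Chow motives. Homological motives are semisimple under (B). By 2.2, idempotents and isomorphisms between the $M^i$ lift from homological to rational equivalence. Cancelling contractible summands, we may thus assume that the differentials are homologically trivial.

The weight spectral sequence for the realisation of $M$ degenerates at $E_2$. Now $E_1=E_2$ is the sum of the realisations of the $M^i$. Hence $u$ is represented by a chain map with homologically trivial components. These components are nilpotent by 2.2.

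So some power of $u$ is zero on the weight complex. Such an endomorphism is nilpotent [Bo, Th. 3.3.1]. ∎
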